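\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{NFT}[subsection]{Normal Form Theorem}
\theoremstyle{definition}
\newtheorem{eg}[subsection]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mfo}{\mathfrak{o}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Fpb}{\overline{F'}}
\newcommand{\Db}{\overline{D}}
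\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\begin{document}

\title[Wild division algebras of prime degree]{Wild division algebras over Henselian fields, cyclicity, and symbols in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a central division algebra of prime degree $p$ over a Henselian valued field is cyclic unless it is the inertial lift of a noncyclic algebra over the residue field. The valuation is arbitrary, defect is allowed, and no roots of unity are assumed. The main case is that of a field of characteristic $0$ whose residue field is imperfect of characteristic $p$. The proof rests on a normal form for linear forms on purely inseparable extensions of exponent one. This normal form also removes the prime-to-$p$ extensions from Kato's method of writing logarithmic differential forms as sums of symbols: over any field of characteristic $p$ and $p$-rank $n$, every class in $K^M_q/p$ is a sum of at most $\binom nq$ symbols, and so is a single symbol when $q=n$.
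\end{abstract}

\maketitle

\section*{Introduction}

Albert asked whether every central division algebra of prime degree $p$ is cyclic; see \cite[Problem 1.1]{ABGV}. The answer is yes for $p=2$, for $p=3$ by Wedderburn \cite{We}, and for $p=5$ by a recent theorem of Belmans and Van den Bergh \cite{BV}. It is unknown for every $p\ge 7$. Valuations have produced many noncrossed products of composite degree, so a field $F$ with a Henselian valuation is a natural place to look for a counterexample. If the residue field $\Fb$ has characteristic different from $p$, nothing is found there beyond what already exists over $\Fb$. In residue characteristic $p$, however, there are \emph{wild} algebras, whose residue algebra is a purely inseparable field extension of $\Fb$. These were investigated by Kato \cite{Ka79}, Saltman \cite{Sa} and Tignol \cite{Ti90,Ti92}. Garibaldi and Petersson \cite{GP} related their invariants to Kato's filtration on Milnor $K$-theory, assuming that the algebra is a symbol algebra.

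In Part \ref{p.HENS} we show that wild algebras of prime degree are always cyclic. This reduces Albert's problem over a Henselian field completely to the residue field.

\begin{thmA}
Let $F$ be a field with a Henselian valuation and let $D$ be a central division $F$-algebra of prime degree $p$. Then $D$ is noncyclic if and only if its residue algebra $\Db$ is a noncyclic central division algebra of degree $p$ over $\Fb$.
\end{thmA}

There is no hypothesis on the value group, the residue field, the defect, or the roots of unity. We do not settle Albert's problem over arbitrary fields. Theorem A does settle two related problems for all Henselian fields of residue characteristic $p$. First, the $p$-torsion of $\Br(F)$ is generated by cyclic algebras of degree $p$ (Cor.~\ref{c.GEN}). This question also goes back to Albert \cite[\S3]{ABGV}; for general fields it has been answered when $p\le5$ or when adjoining a $p$-th root of unity has degree at most $3$ \cite{Me,Ma}. Second, an algebra of degree $p$ that is split by a Galois extension with group $C_p\rtimes C_r$, where $r$ divides $p-1$, is cyclic (Cor.~\ref{c.SOLV}). Over general fields of characteristic $0$ containing the $p$-th roots of unity, Rowen and Saltman \cite{RS82,RS96} proved this for $r=2,3,4,6$; see also \cite{Vi} and \cite[\S2]{ABGV}.

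Part \ref{p.CHARP} supplies the required facts in characteristic $p$. It also proves the following result on the groups $k_q(E):=K^M_q(E)/p$, which makes no reference to valuations.

\begin{thmB}
Let $E$ be any field of characteristic $p$, and let $q\ge1$.
\begin{enumerate}
\item[(a)] A class in $k_q(E)$ that becomes a symbol over a separable algebraic extension of $E$ is a symbol.
\item[(b)] If $[E:E^p]=p^n$, then every class in $k_q(E)$ is a sum of at most $\binom nq$ symbols. In particular, every class in $k_n(E)$ is a symbol.
\end{enumerate}
\end{thmB}

For instance, if $E$ is the function field of a surface over a perfect field of characteristic $p$, then every element of $K_2(E)/p$ is a symbol. When $p=2$, or when $E$ has no proper finite extensions of degree prime to $p$, the bound in (b) comes out of Kato's argument \cite{Ka82} for the Bloch--Gabber--Kato theorem. That argument is used in this form in \cite{PS,BH}. For other fields it passes to an extension and returns by a transfer, which loses the bound. Part \ref{p.KATO} records what Theorems A and B say about Kato's filtration.

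\smallskip

A word on the proofs. The basic objects are the pairs $(K,s)$ consisting of a purely inseparable extension $K/k$ of exponent one and a linear form $s\colon K\to k$ with $s(1)=1$. For $p=2$, Garibaldi and Petersson \cite[\S3]{GP} identify these pairs with anisotropic bilinear Pfister forms. For odd $p$ we need a nonzero $x\in K$ with
\[
s(x)=s(x^2)=\dots=s(x^{p-1})=0 .
\]
Kato's method solves this system only after an extension of degree prime to $p$. We solve it over $k$ as soon as $[K:k]\ge p^2$, one equation at a time (Th.~\ref{t.KUMMER}). Two observations make this possible. If $[K:k]=p^2$, every subfield $k(x)$ of degree $p$ has a complement $N$ such that $s((xy)^i)=s(x^i)s(y^i)$ for $y\in N$. Moreover, any \emph{single} equation $s(y^j)=0$ can be solved in $N^\times$, because $N^\times/k^\times$ has exponent $p$. The idea of multiplying elements, each of which kills some of the traces, is in the spirit of \cite{RS82}.

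For a wild algebra $D$ in characteristic $0$, the role of $s$ is played by $\frac1p\Trd$. If this form does not lower values, then $\Db$ with the induced form is a pair as above, and Hensel's lemma lifts a solution to $D$. If it lowers some value, we replace the valuation ring by a smaller order. Its reduction has an element of square zero, which makes the system linear. The second argument covers all algebras with defect.

Section \ref{s.SOLV} is essentially known from the work of Albert \cite{Al38}, Merkurjev \cite{Me} and Vishne \cite{Vi}. Lemmas \ref{l.WILDSOLV} and \ref{l.UNITS} are standard ramification theory of the kind used in \cite{Sa,Ti90}. We claim no novelty for the cases of Theorem A that these facts already settle, among them $\chr F=p$ and $\chr\Fb\ne p$. We include proofs so as to treat all cases together.

\tableofcontents

\part{Base fields of characteristic $p$}\label{p.CHARP}

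\section{Unital linear forms on inseparable extensions}\label{s.ULF}

This section contains the result on which both main theorems depend. Throughout, $k$ is a field of characteristic $p>0$ and $K/k$ is a finite field extension with $K^p\subseteq k$.

\subsection{Independence and Kummer elements}\label{ss.INDEP}
Fix a $k$-linear form $s\colon K\to k$ that is \emph{unital}, meaning $s(1)=1$. The bilinear form $(x,y)\mapsto s(xy)$ is nondegenerate on every intermediate field, since $s(xx^{-1})=1$. We call intermediate fields $M$ and $N$ \emph{independent} if
\[
s(xy)=s(x)s(y)\qquad(x\in M,\ y\in N).
\]
In that case $s$ restricts to a $k$-algebra homomorphism $M\cap N\to k$, so $M\cap N=k$. An element $x\in K^\times$ is \emph{$s$-Kummer} if $s(x^i)=0$ for $0<i<p$. Such an element does not lie in $k$.

\subsection{Equivariant logarithmic derivatives}\label{ss.EIGEN}
Let $k'/k$ be a finite Galois extension whose group $\Delta$ is abelian of exponent dividing $p-1$. Then $K':=K\otimes_kk'$ is a field with $K'^p\subseteq k'$. Hence $K'^\times/k'^\times$ is an $\F_p[\Delta]$-module, and it is the direct sum of its eigenspaces for the characters $\chi\colon\Delta\to\F_p^\times$.

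A $k$-derivation $\partial$ of $K$ extends $k'$-linearly to $K'$. The map $y\mapsto\partial y/y$ is a $\Delta$-equivariant homomorphism $K'^\times/k'^\times\to K'$. Suppose that $u$ lies in its image and that $\tau(u)=\chi(\tau)u$ for all $\tau\in\Delta$. Projecting a preimage of $u$ to the $\chi$-eigenspace, we obtain $y\in K'^\times$ with
\begin{equation}\label{e.EIGEN}
\partial y/y=u,\qquad \tau(y)\in k'^\times y^{\chi(\tau)}\quad(\tau\in\Delta).
\end{equation}

\begin{prop}\label{p.COMPL}
Let $M$ be an intermediate field with $[K:M]=p$. Then there is an intermediate field $N$ with $[N:k]=p$ that is independent of $M$. In particular, $K=MN$.
\end{prop}

\begin{proof}
Put $H:=\{h\in K\mid s(Mh)=0\}$. By nondegeneracy $K=M\oplus H$, so $H$ is a hyperplane in the $M$-vector space $K$. A nonzero $M$-derivation $\partial_0$ of $K$ has kernel $M$, so its image is also an $M$-hyperplane. The group $K^\times$ permutes the nonzero $M$-linear forms on $K$ transitively. Hence some multiple $\partial=g\partial_0$, with $g\in K^\times$, has image $H$.

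The $M$-derivations of $K$ form a line over $K$, so $\partial^p=c\partial$ for some $c\in K$. Since $\partial$ commutes with $\partial^p$, we have $\partial(c)=0$, that is, $c\in M$. Since $\partial$ is bijective on $H$, we have $c\neq0$. Replacing $\partial$ by $c\partial$ preserves the image and replaces $c$ by $c^p$. So we may assume $c\in k^\times$.

Let $k':=k(\varepsilon)$ with $\varepsilon^{p-1}=c$, and put $\Delta:=\Gal(k'/k)$. Then $\tau(\varepsilon)=\chi(\tau)\varepsilon$ for an injective character $\chi\colon\Delta\to\F_p^\times$. We denote scalar extension to $k'$ by a prime. The nonzero operator $\partial$ on $K'$ is annihilated by $\prod_{j\in\F_p}(X-j\varepsilon)$, so it has an eigenvalue $j\varepsilon\ne0$. By \ref{ss.EIGEN}, there is $y\in K'^\times$ with $\partial y=j\varepsilon y$ and $\tau(y)\in k'^\times y^{\chi(\tau)}$ for all $\tau$. The field $k'(y)$ has degree $p$ over $k'$ and is $\Delta$-stable. So it equals $N'$ for an intermediate field $N$ of degree $p$ over $k$.

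For $0<i<p$ we have $y^i=\partial(y^i)/(ij\varepsilon)\in H'$. Thus $s(xy^i)=0=s(x)s(y^i)$ for all $x\in M'$. As $1,y,\dots,y^{p-1}$ span $N'$, the fields $M$ and $N$ are independent.
\end{proof}

\begin{thm}\label{t.KUMMER}
If $[K:k]\ge p^2$, then $K$ contains an $s$-Kummer element.
\end{thm}

\begin{proof}
Passing to a subfield, we may assume $[K:k]=p^2$. We show by induction on $j=1,\dots,p-1$ that some $x\in K^\times$ satisfies $s(x^i)=0$ for $1\le i\le j$. For $j=1$, take any nonzero element of $\ker s$.

Let $1<j<p$, and suppose that $x\in K^\times$ satisfies $s(x^i)=0$ for $1\le i<j$. Then $x\notin k$, so $k(x)$ has index $p$ in $K$. By Prop.~\ref{p.COMPL}, there is a field $N$ of degree $p$ over $k$ that is independent of $k(x)$. Choose $g\in N^\times$ with $s(g)=0$ and a positive integer $l$ with $jl\equiv1\bmod p$. Put $y:=g^l$. Since $g^p\in k$, we have $y^j\in kg$, so $s(y^j)=0$. Therefore
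\[
s\big((xy)^i\big)=s(x^i)s(y^i)=0\qquad(1\le i\le j).\qedhere
\]
\end{proof}

\begin{eg}
The hypothesis on the degree cannot be dropped. Let $k=\F_3(a,d)$ be a rational function field and let $K=k(x)$ with $x^3=a$. Define $s$ by $s(1)=1$, $s(x)=0$, $s(x^2)=d$. On $\ker s$, the quadratic form $y\mapsto s(y^2)$ has Gram matrix $\left(\begin{smallmatrix}d&a\\a&-d^2\end{smallmatrix}\right)$ in the basis $x,\ x^2-d$. It is anisotropic because $d^3+a^2$ is not a square. So $K$ has no $s$-Kummer element.
\end{eg}

The next theorem confines this obstruction to a single factor of degree $p$. For $p=2$ there is no obstruction, and one recovers \cite[3.2]{GP}. We write $x^I:=x_1^{i_1}\cdots x_n^{i_n}$ for $I=(i_1,\dots,i_n)\in\Z^n$.

\begin{NFT}\label{t.NORMAL}
If $[K:k]=p^n$ with $n\ge1$, then $K/k$ has a $p$-basis $x_1,\dots,x_n$ such that $s(x^I)=0$ whenever one of $i_1,\dots,i_{n-1}$ is not divisible by $p$.
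\end{NFT}

\begin{proof}
There is nothing to prove for $n=1$. Let $n\ge2$. Choose a subfield $M\supseteq k$ of index $p$, and $N$ as in Prop.~\ref{p.COMPL}. By induction, $M/k$ has a $p$-basis $x_1,\dots,x_{n-2},z$ with the stated property. Put $K_0:=k(z)N$, which has degree $p^2$ over $k$. Since $M$ and $N$ are independent,
\[
s\big(x_1^{i_1}\cdots x_{n-2}^{i_{n-2}}K_0\big)=0
\]
unless $p$ divides all of $i_1,\dots,i_{n-2}$. By Th.~\ref{t.KUMMER}, $K_0$ contains an $s$-Kummer element $x_{n-1}$. By Prop.~\ref{p.COMPL}, $K_0=k(x_{n-1},x_n)$ with $k(x_n)$ independent of $k(x_{n-1})$. Then $s(x_{n-1}^ix_n^j)=0$ if $p\nmid i$, so $x_1,\dots,x_n$ is as required.
\end{proof}

\section{A criterion for symbols}\label{s.CRIT}

We now translate the Normal Form Theorem into the language of differential forms. In this section and the next, $E$ is a field of characteristic $p$ and $k:=E^p$.

\subsection{Logarithmic forms}\label{ss.LOG}
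We recall some standard facts, for which see \cite[Ch.~9]{GS}. Write $\Omega^q_E$ for the space of absolute differential $q$-forms, and $\dlog x:=dx/x$. If $a_1,\dots,a_q\in E$ are $p$-independent over $k$, then $da_1\wedge\dots\wedge da_q\neq0$, and
\begin{equation}\label{e.DEP}
da\wedge da_1\wedge\dots\wedge da_q=0\iff a\in k(a_1,\dots,a_q).
\end{equation}

The Cartier operator $\Car$ is an additive map from closed $q$-forms to $q$-forms. It kills exact forms, fixes each form $\dlog x_1\wedge\dots\wedge\dlog x_q$, and satisfies $\Car(e^p\omega)=e\,\Car(\omega)$ for $e\in E$. Let $\nu_E(q)$ be the group of closed $q$-forms fixed by $\Car$. The Bloch--Gabber--Kato theorem \cite[2.1]{BK} says that
\[
\{x_1,\dots,x_q\}\mapsto\dlog x_1\wedge\dots\wedge\dlog x_q
\]
defines an isomorphism $k_q(E)\to\nu_E(q)$. We identify the two groups. In particular, $\nu_E(1)=\dlog E^\times$, which is Cartier's theorem.

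Let $E'/E$ be a finite separable extension and put $k':=E'^p$. Then $E'=E\otimes_kk'$ and $\Omega^q_{E'}=\Omega^q_E\otimes_kk'$, and the inclusion $\Omega^q_E\subseteq\Omega^q_{E'}$ is compatible with $d$ and $\Car$.

\begin{thm}\label{t.CRIT}
For a nonzero $\omega\in\nu_E(q)$ with $q\ge1$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\omega$ is a symbol.
\item[(ii)] $\omega$ becomes a symbol over a separable algebraic extension of $E$.
\item[(iii)] $\omega=f\,da_1\wedge\dots\wedge da_q$ for some $f,a_1,\dots,a_q\in E$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) is trivial.

(ii) $\Rightarrow$ (iii). We may take the extension $E'/E$ to be finite. The set
\[
K:=\{a\in E\mid da\wedge\omega=0\}
\]
is a subfield of $E$ containing $k$. It is the kernel of a $k$-linear map, so the corresponding subfield of $E'$ is $K\otimes_kk'$. By (ii) and \eqref{e.DEP}, the latter has degree $p^q$ over $k'$. Hence $K/k$ has a $p$-basis $a_1,\dots,a_q$. The forms $da_i$ are linearly independent and $da_i\wedge\omega=0$ for all $i$. This gives (iii).

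(iii) $\Rightarrow$ (i). Put $K:=k(a_1,\dots,a_q)$, so that $[K:k]=p^q$. For any $p$-basis $x=(x_1,\dots,x_q)$ of $K/k$, put $\omega_x:=\dlog x_1\wedge\dots\wedge\dlog x_q$. Then $\omega=g\omega_x$ for some $g\in E^\times$. From $d\omega=0$ and \eqref{e.DEP} we get $g\in K$. Thus
\[
g=\sum_Ig_I^px^I,\qquad I\in\{0,\dots,p-1\}^q,\quad g_I\in E.
\]
All forms in $K\omega=K\omega_x$ are closed, and $x^J\omega_x$ is exact unless $J\equiv0\bmod p$. It follows that $\Car(K\omega)\subseteq E\omega$ and that
\begin{equation}\label{e.COEFF}
\Car(x^{-I}\omega)=g_I\,\omega_x .
\end{equation}

We may therefore define $s\colon K\to k$ by $\Car(z\omega)=s(z)^{1/p}\omega$. This map is $k$-linear and does not depend on $x$. It is unital because $\Car(\omega)=\omega$. Now choose $x$ as in Th.~\ref{t.NORMAL}. By \eqref{e.COEFF}, $g_I=0$ unless $i_1=\dots=i_{q-1}=0$, so $g\in k(x_q)$. Also, \eqref{e.COEFF} for $I=0$ gives $g_0=g$.

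The $1$-form $\theta:=g\dlog x_q$ is therefore closed, and $\Car(\theta)=g_0\dlog x_q=\theta$. By Cartier's theorem, $\theta=\dlog y$ for some $y\in E^\times$. Hence $\omega=\{x_1,\dots,x_{q-1},y\}$.
\end{proof}

This proves Theorem B(a). It also proves the case $q=n$ of Theorem B(b), because (iii) is then automatic.

\section{Symbol length}\label{s.LENGTH}

To finish the proof of Theorem B we follow Kato's lexicographic induction \cite{Ka82}. We carry it out equivariantly, so that Th.~\ref{t.CRIT} can take the place of the transfer.

\subsection{Coordinates}\label{ss.COORD}
Suppose that $E/k$ has a finite $p$-basis $b_1,\dots,b_n$, and put $E_j:=k(b_1,\dots,b_j)$, with $E_0=k$. The derivations $\partial_j:=b_j\,\partial/\partial b_j$ commute and satisfy $\partial_j^p=\partial_j$. The operator $P_j:=1-\partial_j^{p-1}$ is the projection onto $\ker\partial_j$ along $\partial_jE$. We call $P_1\cdots P_n(a)\in k$ the \emph{constant term} of $a\in E$.

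For an increasing sequence $r=(r_1<\dots<r_q)$ in $\{1,\dots,n\}$, put
\[
\omega_r:=\dlog b_{r_1}\wedge\dots\wedge\dlog b_{r_q}.
\]
These $\binom nq$ forms are a basis of $\Omega^q_E$, and we order their indices lexicographically. The \emph{leading term} of a nonzero form $\sum a_r\omega_r$ is its nonzero term of largest index.

The de Rham complex is graded by the exponents $I\in(\Z/p)^n$ of the monomials $b^I$. On the part of degree $I$, the differential is exterior multiplication by $\sum i_j\dlog b_j$, so this part is exact for $I\ne0$. Hence $\Car$ acts on a closed form by replacing each coefficient $a_r$ by the $p$-th root of its constant term.

\begin{prop}\label{p.LEAD}
For every nonzero $\omega\in\nu_E(q)$ there is a symbol in $\nu_E(q)$ with the same leading term.
\end{prop}

\begin{proof}
Let $f\omega_t$ be the leading term of $\omega$. Since $\Car(\omega)=\omega$, the constant term of $f$ is $f^p$.

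Let $j\notin t$, and consider the coefficient of $\dlog b_j\wedge\omega_t$ in $d\omega=0$. Replacing an entry $l<j$ of $t$ by $j$ gives an index larger than $t$, which does not occur in $\omega$. Hence
\begin{equation}\label{e.CLOSED}
\partial_jf\in\sum_{l\in t,\ l>j}\partial_lE\qquad(j\notin t).
\end{equation}
Put $t_0:=0$ and $g_q:=f$, and define $g_{i-1}:=P_{t_i}(g_i)$ for $i=q,\dots,1$. Then $\partial_jg_i=0$ for all $j>t_i$. This is clear for $j\in t$, and it follows from \eqref{e.CLOSED} for $j\notin t$. Thus $g_i\in E_{t_i}$. In particular, $g_0$ lies in $k$, so it is the constant term $f^p$ of $f$. Consequently no $g_i$ is zero.

In a separable closure of $k$, choose $\varepsilon_1,\dots,\varepsilon_q$ with $\varepsilon_i^{p-1}=(g_{i-1}/g_i)^p\in k^\times$. Then
\[
(\varepsilon_1\cdots\varepsilon_q)^{p-1}=(g_0/f)^p=g_0^{p-1}.
\]
After multiplying $\varepsilon_1$ by an element of $\F_p^\times$, we have $\varepsilon_1\cdots\varepsilon_q=g_0$. Put $k':=k(\varepsilon_1,\dots,\varepsilon_q)$ and $\Delta:=\Gal(k'/k)$. The group $\Delta$ acts on $\varepsilon_i$ by a character $\chi_i\colon\Delta\to\F_p^\times$, and $\chi_1\cdots\chi_q=1$. Primes denote scalar extension from $k$ to $k'$; note that $E'^p=k'$. The elements
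\[
f_i:=\varepsilon_i\,g_i/g_{i-1}\in E'_{t_i}
\]
satisfy $f_1\cdots f_q=f$ and $P_{t_i}(f_i)=\varepsilon_i=f_i^p$.

Write $\partial:=\partial_{t_i}$. By Jacobson's formula, the operator $\partial+f_i$ on $E'_{t_i}$ satisfies
\[
(\partial+f_i)^p=\partial^p+f_i^p+\partial^{p-1}(f_i)=\partial+f_i .
\]
So it has an eigenvector $z$ with an eigenvalue $j\in\F_p$, and then $f_i=\partial y/y$ for $y=b_{t_i}^j/z$. By \ref{ss.EIGEN}, we can choose $y_i\in(E'_{t_i})^\times$ with
\[
\partial_{t_i}y_i/y_i=f_i,\qquad\tau(y_i)\in k'^\times y_i^{\chi_i(\tau)}\quad(\tau\in\Delta).
\]

Put $\eta:=\dlog y_1\wedge\dots\wedge\dlog y_q$. The form $\dlog y_i$ involves only the $\dlog b_j$ with $j\le t_i$, so $\eta$ has leading term $f_1\cdots f_q\,\omega_t=f\omega_t$. Since $\chi_1\cdots\chi_q=1$, the form $\eta$ is $\Delta$-invariant. Hence $\eta\in\nu_E(q)$. It is a symbol over $E'$, and therefore over $E$ by Th.~\ref{t.CRIT}.
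\end{proof}

\begin{proof}[Proof of Theorem B(b)]
Subtracting the symbol of Prop.~\ref{p.LEAD} from $\omega$ gives zero or lowers the index of the leading term. There are only $\binom nq$ indices.
\end{proof}

\part{Henselian base fields}\label{p.HENS}

\section{Solvable subfields}\label{s.SOLV}

For this section only, $F$ is an arbitrary field. Let $D$ be a central division $F$-algebra of prime degree $p$. We show that a maximal subfield with solvable Galois closure has a partner of the same kind.

\subsection{Kummer elements}\label{ss.ALBERT}
An element $x\in D$ is a \emph{Kummer element} if $x\notin F$ and $x^p\in F$. By Albert's criterion \cite[Ch.~XI, \S4]{Al61}, which holds in every characteristic, $D$ is cyclic if and only if it contains a Kummer element.

If $\chr F=0$, we put $s:=\frac1p\Trd$, a linear form with $s(1)=1$. Suppose that $x\ne0$ and
\begin{equation}\label{e.NEWTON}
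s(x^j)=0\qquad(0<j<p).
\end{equation}
By Newton's identities, the reduced characteristic polynomial of $x$ has the form $X^p-c$. Also $x\notin F$, because $s(x)=0$. So $x$ is a Kummer element.

\subsection{The set-up}\label{ss.SETUP}
Call a separable maximal subfield $L\subset D$ \emph{solvable} if its Galois closure has solvable Galois group. By Galois's theorem, that group is $C_p\rtimes C_r$ with $r$ dividing $p-1$. So there is a finite Galois extension $F'/F$, with group $\Delta$ of order prime to $p$, such that $L':=L\otimes_FF'$ is cyclic over $F'$. If $\chr F=0$, we choose $F'$ to contain a primitive $p$-th root of unity $\zeta$.

The algebra $D':=D\otimes_FF'$ is a division algebra on which $\Delta$ acts with fixed ring $D$. The extension $L'/F$ is Galois with group $C\rtimes\Delta$, where $C=\Gal(L'/F')=\langle\sigma\rangle$. Define $\chi\colon\Delta\to\F_p^\times$ by $\tau\sigma\tau^{-1}=\sigma^{\chi(\tau)}$.

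\begin{prop}\label{p.PARTNER}
There is $\beta\in D'^\times$ such that $\beta l\beta^{-1}=\sigma(l)$ for $l\in L'$, $\beta^p\in F'$, and $\tau(\beta)\in F'^\times\beta^{\chi(\tau)}$ for $\tau\in\Delta$.
\end{prop}

\begin{proof}
Put $T:=L'^\times/F'^\times$. By the Skolem--Noether theorem, the normalizer of $L'$ in $D'^\times$, taken modulo $F'^\times$, is an extension of $C$ by $T$. If $\beta$ induces $\sigma$ on $L'$, then $\beta^p$ lies in $L'$ and commutes with $\beta$, so $\beta^p\in F'$. Thus the extension splits. Its splittings form a torsor under the group of cocycles $Z^1(C,T)$, compatibly with the action of $\Delta$. The proposition asserts that some splitting is $\Delta$-invariant. So it suffices to prove that $H^1(\Delta,Z^1(C,T))=0$.

The coboundary map $T\to Z^1(C,T)$ has cokernel $H^1(C,T)$, which is killed by $p$. Its kernel $T^C$ is also killed by $p$, because the norm map of $C$ on $T$ is trivial. As $|\Delta|$ is prime to $p$, it follows that $H^1(\Delta,T)$ maps onto $H^1(\Delta,Z^1(C,T))$.

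By Hilbert's Theorem 90 for $L'/L$, the group $H^1(\Delta,T)$ embeds in the kernel of $H^2(\Delta,F'^\times)\to H^2(\Delta,L'^\times)$. This kernel is killed by $p$, as one sees by applying $N_{L'/F'}$. It is also killed by $|\Delta|$, so it is zero.
\end{proof}

The field $M':=F'(\beta)$ is $\Delta$-stable. So $M'=M\otimes_FF'$ for a maximal subfield $M$ of $D$.

\begin{cor}[Albert \cite{Al38}]\label{c.CHARP}
If $\chr F=p$ and $D$ has a solvable maximal subfield, then $D$ is cyclic.
\end{cor}

\begin{proof}
We have $M^p\subseteq F'\cap D=F$, so $M$ contains a Kummer element.
\end{proof}

\subsection{Characteristic zero}\label{ss.CHARZ}
Suppose that $\chr F=0$. Choose $\alpha\in L'^\times$ with $\sigma(\alpha)=\zeta\alpha$. Then
\[
a:=\alpha^p\in F'^\times,\qquad b:=\beta^p\in F'^\times,\qquad\beta\alpha=\zeta\alpha\beta .
\]
For $\tau\in\Delta$, the element $\tau(\alpha)$ is again an eigenvector of $\sigma$, and it does not lie in $F'$. So there is a map $\psi\colon\Delta\to\F_p^\times$ with
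\begin{equation}\label{e.TWIST}
\tau(\alpha)\in F'^\times\alpha^{\psi(\tau)},\qquad\tau(\beta)\in F'^\times\beta^{\chi(\tau)}.
\end{equation}
The form $s$ extends to $D'$, and $s(\alpha^i\beta^j)=0$ unless $p$ divides both $i$ and $j$. Hence
\begin{equation}\label{e.FACTOR}
s(xy)=s(yx)=s(x)s(y)\qquad(x\in L',\ y\in M').
\end{equation}
These relations are symmetric in $(L,\alpha)$ and $(M,\beta)$, up to replacing $\zeta$ by $\zeta^{-1}$.

\section{Wild algebras}\label{s.WILD}

We now bring in the valuation and prove the main case of Theorem A.

\subsection{Henselian fields}\label{ss.HENS}
From now on, $F$ carries a Henselian valuation $\lambda$ of arbitrary rank. We write $\mfo$ for the valuation ring, $\mfp$ for its maximal ideal, and $\Fb$ for the residue field. For $F'$ we write $\mfo'$, $\mfp'$, $\Fpb$. We use Hensel's lemma in the following form: for $r$ polynomials over $\mfo$ in $r$ variables, a common zero modulo $\mfp$ at which the Jacobian matrix is invertible lifts uniquely to a common zero in $\mfo^r$.

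The valuation extends uniquely to $D$, by $\lambda(x)=\frac1p\lambda(\Nrd x)$. We write $\mfo_D$ for its valuation ring and $\Db$ for the residue algebra. The valuation likewise extends to $D'$, where it is $\Delta$-invariant.

By Ostrowski's theorem, the degree of a finite field extension is the product of the residue degree, the ramification index and the defect. The defect is a power of $\chr\Fb$, and is $1$ if $\chr\Fb=0$. The same holds for division algebras \cite{Dr}. In particular, $[\Db:\Fb]$ divides $p^2$, and every element of $\Db$ has degree $1$ or $p$ over $\Fb$.

We call $D$ \emph{wild} if $\chr\Fb=p$ and $\Db$ is a purely inseparable field extension of $\Fb$, possibly trivial. In that case $\Db^{\,p}\subseteq\Fb$. For the rest of this section, $D$ is wild.

\begin{lem}\label{l.WILDSOLV}
Every separable maximal subfield $L$ of $D$ is solvable.
\end{lem}

\begin{proof}
Let $G\subseteq S_p$ be the group of the Galois closure of $L/F$. Its ramification subgroup $V$ is a normal $p$-subgroup, and the fixed field of $V$ is tamely ramified over $F$ \cite[\S5.3]{EP}.

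Suppose that $V$ is trivial. Then $L/F$ is tamely ramified: it is defectless, its ramification index is prime to $p$, and its residue extension is separable. Since $[L:F]=p$, the field $\Lb\subseteq\Db$ is separable of degree $p$ over $\Fb$. This contradicts wildness. So $V$ has order $p$, and $G$ lies in the normalizer of $V$ in $S_p$, which is solvable.
\end{proof}

In the next two statements we assume $\chr F=0$. We fix a maximal subfield $L$ and use the notation of \ref{ss.SETUP} and \ref{ss.CHARZ}.

\begin{lem}\label{l.UNITS}
\begin{enumerate}
\item[(a)] If $\lambda(\beta)\notin\lambda(F'^\times)$, then $D$ contains a Kummer element.
\item[(b)] Suppose that $\lambda(\beta)=0$ and that $\bar b$ is not a $p$-th power in $\Fpb$. Then
\[
\lambda\Big(\sum_{i=0}^{p-1}c_i\beta^i\Big)=\min_i\lambda(c_i)\qquad(c_i\in F'),
\]
and $\Mb\not\subseteq\Fpb$.
\end{enumerate}
The same statements hold with $(\alpha,a,L)$ in place of $(\beta,b,M)$.
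\end{lem}

\begin{proof}
(a) The class of $\lambda(\beta)$ modulo $\lambda(F'^\times)$ has order $p$. Since $\lambda(\tau\beta)=\lambda(\beta)$, \eqref{e.TWIST} forces $\chi=1$. So the line $F'\beta$ is $\Delta$-stable. By Hilbert's Theorem 90 it contains a nonzero element of $D$, and this is a Kummer element.

(b) The residues of $1,\beta,\dots,\beta^{p-1}$ are linearly independent over $\Fpb$. This gives the formula, and shows that $p$ divides $[\overline{M'}:\Fb]$. Both $[\overline{M'}:\Mb]$ and $[\Fpb:\Fb]$ divide $|\Delta|$. Hence $p$ divides $[\Mb:\Fb]$, and $\Mb\not\subseteq\Fpb$.
\end{proof}

\begin{prop}\label{p.NILP}
Suppose that $\lambda(\alpha)=\lambda(\beta)=0$ and that $\bar a$ or $\bar b$ is a $p$-th power in $\Fpb$. Then $D$ contains a Kummer element.
\end{prop}

\begin{proof}
By symmetry, and after multiplying $\alpha$ by a unit of $F'$, we may assume $\bar a=1$. Consider the orders
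\[
R:=\bigoplus_{0\le i,j<p}\mfo'\alpha^i\beta^j\subset D',\qquad S:=\bigoplus_{0\le j<p}\mfo'\beta^j\subset M'.
\]
They are $\Delta$-stable by \eqref{e.TWIST}, and $s(R)\subseteq\mfo'$. Since $\bar\zeta=1$, the ring
\[
R/\mfp'R=\Fpb[A,B]/(A^p-1,\ B^p-\bar b)
\]
is commutative; here $A$ and $B$ are the images of $\alpha$ and $\beta$. We proceed in three steps.

\smallskip
\emph{Step 1. There is $w\in L\cap R$ with $s(w)=1$ whose image in $R/\mfp'R$ is $(A-1)^{p-1}$.}

The residue of $\alpha$ in $\overline{L'}$ is $1$, and so is the residue of each $\tau(\alpha)$. Hence $\tau(\alpha)\in(1+\mfp')\alpha^{\psi(\tau)}$. Put
\[
w:=|\Delta|^{-1}\sum_{\tau\in\Delta}\tau(1+\alpha+\dots+\alpha^{p-1}).
\]
Each summand has $s$-value $1$, and its image is $1+A+\dots+A^{p-1}=(A-1)^{p-1}$. So $w$ is as required. Note that $w^2\in\mfp'R$.

\smallskip
\emph{Step 2. There are $z\in M$ and $c\in F'^\times$ such that $z_0:=z/c$ lies in $S$ and $1,z_0,\dots,z_0^{p-1}$ is an $\mfo'$-basis of $S$.}

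It suffices that $z_0\in S$ and that its image generates the $\Fpb$-algebra $S/\mfp'S$. Suppose first that $\bar b$ is not a $p$-th power. By Lemma \ref{l.UNITS}(b), $S$ is the valuation ring of $M'$, and some integral $z\in M$ has residue outside $\Fpb$. Take this $z$ and $c=1$.

Otherwise we may assume $\bar b=1$. As in Step 1, $\tau(\beta)\in(1+\mfp')\beta^{\chi(\tau)}$. By Hensel's lemma, $\chi$ lifts to a character $\tilde\chi\colon\Delta\to\mfo^\times$ with values in the $(p-1)$-st roots of unity. Put
\[
z_0:=\sum_{\tau\in\Delta}\tilde\chi(\tau)^{-1}\,\tau(\beta-1).
\]
Its image in $S/\mfp'S=\Fpb[B]/(B-1)^p$ is congruent to $|\Delta|(B-1)$ modulo $(B-1)^2$, so it is a generator. The line $F'z_0$ is $\Delta$-stable. By Hilbert's Theorem 90 it contains a nonzero element $z=cz_0$ of $M$.

\smallskip
\emph{Step 3. Solving \eqref{e.NEWTON}.}

Let $y_1,\dots,y_p\in M$ be the basis dual to $1,z,\dots,z^{p-1}$, so that $s(z^{j-1}y_i)=\delta_{ij}$. The form $(x,y)\mapsto s(xy)$ is unimodular on $S$, as one sees in the basis of powers of $\beta$. The elements $c^{i-1}y_i$ are dual to the powers of $z_0$, so they lie in $S$. For $t\in(F')^{p-1}$ put
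\[
x(t):=z+w\sum_{i=1}^{p-1}t_iy_i .
\]
Since $z$, $w$ and the $y_i$ lie in $D$, the equations
\begin{equation}\label{e.SYSTEM}
s\big(x(t)^j\big)=0\qquad(0<j<p)
\end{equation}
are polynomial equations in $t$ with coefficients in $F$.

Substitute $t_i=c^iu_i$. Then $x(t)/c=z_0+w\sum_iu_ic^{i-1}y_i$ has coefficients in $R$, so the polynomials $f_j(u):=s((x(t)/c)^j)$ lie in $\mfo'[u]$. Modulo $\mfp'R$, the ring $R$ is commutative and $w^2$ vanishes. Using \eqref{e.FACTOR} and $s(w)=1$, we get
\[
f_j(u)\equiv s(z_0^j)+j\sum_iu_i\,s\big(wz_0^{j-1}c^{i-1}y_i\big)=s(z_0^j)+ju_j\pmod{\mfp'} .
\]
The reduced system has exactly one zero, and its Jacobian matrix is invertible. By Hensel's lemma, the $f_j$ have exactly one common zero in $(\mfo')^{p-1}$.

In other words, \eqref{e.SYSTEM} has exactly one solution $t\in(F')^{p-1}$ with $\lambda(t_i)\ge i\lambda(c)$ for all $i$. These conditions are $\Delta$-invariant, so $t\in F^{p-1}$ and $x:=x(t)$ lies in $D$. Finally, the homomorphism $R\to S/\mfp'S$ given by $\alpha\mapsto1$, $\beta\mapsto B$ kills $w$. It sends $x/c$ to the image of $z_0$, which is nonzero. So $x\neq0$, and $x$ is a Kummer element by \ref{ss.ALBERT}.
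\end{proof}

\begin{thm}\label{t.WILD}
Every wild central division algebra of degree $p$ over a Henselian field is cyclic.
\end{thm}

\begin{proof}
If $\chr F=p$, choose a separable maximal subfield and apply Lemma \ref{l.WILDSOLV} and Cor.~\ref{c.CHARP}. So let $\chr F=0$, and suppose that $D$ contains no Kummer element.

Let $L$ be \emph{any} maximal subfield of $D$. By Lemma \ref{l.UNITS}(a), we may scale the corresponding $\alpha$ and $\beta$ to have value $0$. By Prop.~\ref{p.NILP}, neither $\bar a$ nor $\bar b$ is a $p$-th power in $\Fpb$. So Lemma \ref{l.UNITS}(b) applies to both $L$ and $M$. If $x=\sum c_i\alpha^i\in L$, then $s(x)=c_0$, and hence $\lambda(s(x))\ge\lambda(x)$. Every element of $D$ lies in some maximal subfield. Therefore
\[
\lambda(s(x))\ge\lambda(x)\qquad(x\in D),
\]
and $s$ induces a unital linear form $\bar s\colon\Db\to\Fb$.

Now fix one $L$. The subfields $\Lb$ and $\Mb$ of $\Db$ both differ from $\Fb$, by Lemma \ref{l.UNITS}(b). They are independent with respect to $\bar s$, by \eqref{e.FACTOR}. So they are distinct by \ref{ss.INDEP}, and $[\Db:\Fb]=p^2$.

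By Th.~\ref{t.KUMMER}, there is $z\in\mfo_D$ whose residue $\bar z$ is $\bar s$-Kummer. The elements $1,\bar z,\dots,\bar z^{p-2}$ are linearly independent over $\Fb$. By nondegeneracy, there are $y_1,\dots,y_{p-1}\in\mfo_D$ with $\bar s(\bar z^{j-1}\bar y_i)=\delta_{ij}$ for $0<i,j<p$. The polynomials
\[
f_j(t):=s\Big(\big(z+\textstyle\sum_it_iy_i\big)^j\Big)\qquad(0<j<p)
\]
have coefficients in $\mfo$. Modulo $\mfp$ they vanish at $t=0$. Since $\Db$ is commutative, their Jacobian matrix at that point reduces to the invertible matrix $(j\delta_{ij})$. By Hensel's lemma they have a common zero $t$ with all $t_i\in\mfp$.

The element $x=z+\sum t_iy_i$ has residue $\bar z\neq0$ and satisfies \eqref{e.NEWTON}. So it is a Kummer element, a contradiction.
\end{proof}

\section{Applications to the cyclicity problem}\label{s.APPL}

What remains of Theorem A is classical. In this section $\Fb$ has arbitrary characteristic.

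\subsection{Inertial algebras}\label{ss.INERT}
We call $D$ \emph{inertial} if $\Db$ is central of degree $p$ over $\Fb$. Every central division algebra over $\Fb$ has an inertial lift, unique up to isomorphism, and lifting defines a homomorphism $\Br(\Fb)\to\Br(F)$ \cite[Th.~2.8]{JW}. We also use that, for any $D$, the center of $\Db$ is normal over $\Fb$ \cite[Prop.~1.7]{JW}.

Two further observations will be needed.
\begin{enumerate}
\item[(a)] If $\Db$ contains a cyclic extension $\Fb(\bar x)$ of degree $p$, then $D$ is cyclic. Indeed, $F(x)/F$ is unramified with residue field $\Fb(\bar x)$, and so is cyclic.
\item[(b)] If $D$ is inertial, then $[\Lb:\Fb]=p$ for every maximal subfield $L$. Indeed, $D$ has a basis $1=e_1,\dots,e_{p^2}$ in $\mfo_D$ whose residues are linearly independent. Take a nonzero element of $L$ with zero coefficient at $e_1$, and scale it so that its coefficients are integral and one of them is a unit. Its residue then lies outside $\Fb$.
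\end{enumerate}

\begin{proof}[Proof of Theorem A]
Suppose first that $D$ is inertial. If $\Db$ is cyclic, then so is $D$, by \ref{ss.INERT}(a). Conversely, let $L\subset D$ be cyclic of degree $p$. Then $\Lb/\Fb$ is normal of degree $p$, so it is cyclic or purely inseparable. In either case $\Db$ is cyclic, by Albert's criterion.

Now suppose that $D$ is not inertial; we must show that it is cyclic. Since $[\Db:\Fb]$ divides $p^2$, the algebra $\Db$ is commutative, and hence normal over $\Fb$. The separable closure of $\Fb$ in $\Db$ is a simple extension, so it has degree $1$ or $p$. If it has degree $p$, it is cyclic, and \ref{ss.INERT}(a) applies. Otherwise $\Db/\Fb$ is purely inseparable. If $\chr\Fb=p$, then $D$ is wild and Th.~\ref{t.WILD} applies.

If $\chr\Fb\neq p$, then $\Db=\Fb$, and any maximal subfield $L$ is totally ramified. Choose $x\in L^\times$ with $\lambda(x)\notin\lambda(F^\times)$. Then $x^p=cu$ with $c\in F^\times$ and with $u\in L$ a unit of residue $1$. By Hensel's lemma, $u=v^p$ for a unit $v\in L$. So $x/v$ is a Kummer element.
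\end{proof}

\begin{cor}\label{c.EQUIV}
All central division algebras of degree $p$ over $F$ are cyclic if and only if all those over $\Fb$ are.
\end{cor}

\begin{proof}
Combine Theorem A with the existence of inertial lifts.
\end{proof}

\begin{cor}\label{c.GEN}
If the $p$-torsion of $\Br(\Fb)$ is generated by cyclic algebras of degree $p$, then so is the $p$-torsion of $\Br(F)$. This conclusion holds whenever $\chr\Fb=p$.
\end{cor}

\begin{proof}
Over a field of characteristic $p$, the $p$-torsion of the Brauer group is generated by cyclic algebras of degree $p$ \cite[Ch.~VII]{Al61}. So the second assertion follows from the first, and in proving the first we may assume $\chr F\ne p$.

By a theorem of Merkurjev \cite{Me}, the $p$-torsion of $\Br(F)$ is generated by division algebras $D$ of degree $p$. By Theorem A, such a $D$ is cyclic or inertial. In the latter case, write $[\Db]$ as a sum of classes of cyclic division algebras of degree $p$. Their inertial lifts are cyclic, and the classes of these lifts add up to $[D]$.
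\end{proof}

\begin{cor}\label{c.SOLV}
Suppose that $\chr\Fb=p$. If $D$ has a solvable maximal subfield, then $D$ is cyclic. In particular, $D$ is cyclic if it is split by a Galois extension with group $C_p\rtimes C_r$, where $r$ divides $p-1$.
\end{cor}

\begin{proof}
By Theorem A, we may assume that $D$ is inertial, and it suffices to prove that $\Db$ is cyclic. Let $L$ be a solvable maximal subfield. Then $[\Lb:\Fb]=p$ by \ref{ss.INERT}(b). If $\Lb/\Fb$ is inseparable, then $\Db$ contains a Kummer element. Otherwise $L/F$ is unramified, so $\Lb$ is a solvable maximal subfield of $\Db$, and Cor.~\ref{c.CHARP} applies.

For the last assertion, the fixed field of $C_r$ has degree $p$. It splits $D$ because $r$ is prime to $p$, and so it embeds in $D$.
\end{proof}

\part{Connections with $K$-theory}\label{p.KATO}

\section{Kato's filtration}\label{s.KATO}

We conclude by specializing to the setting of \cite[Part 3]{GP}. Thus $F$ has characteristic $0$ and contains a primitive $p$-th root of unity. The Henselian valuation $\lambda$ is discrete, with value group $\Z$ and uniformizer $\pi$, and $\chr\Fb=p$.

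\subsection{Depth}\label{ss.DEPTH}
Put $m:=p\lambda(p)/(p-1)$. For $d\ge1$, let $U^dk_q(F)$ be the subgroup generated by the symbols with first slot in $1+\mfp^d$, and put $U^0k_q(F):=k_q(F)$. Then $U^{m+1}k_q(F)=0$. The \emph{depth} of a nonzero class is the largest $d$ such that it lies in $U^dk_q(F)$.

The graded pieces are known \cite{Ka82,BK}; see the summary in \cite[14.2]{GP}. For $d=0$, there is an isomorphism
\[
k_q(\Fb)\oplus k_{q-1}(\Fb)\to\gr^0k_q(F),
\]
given by lifting symbols, with $\pi$ as an extra slot on the second summand. For $0<d\le m$, there is a surjection $\Omega^{q-1}_{\Fb}\oplus\Omega^{q-2}_{\Fb}\to\gr^dk_q(F)$, given on the two summands by
\begin{align*}
\bar x\dlog\bar a_1\wedge\dots\wedge\dlog\bar a_{q-1}&\mapsto\{1+x\pi^d,a_1,\dots,a_{q-1}\},\\
\bar x\dlog\bar a_1\wedge\dots\wedge\dlog\bar a_{q-2}&\mapsto\{1+x\pi^d,a_1,\dots,a_{q-2},\pi\}.
\end{align*}
For $0<d<m$, this identifies $\gr^dk_q(F)$ with $\Omega^{q-1}_{\Fb}$ if $p\nmid d$. If $p\mid d$, it identifies $\gr^dk_q(F)$ with the quotient of $\Omega^{q-1}_{\Fb}\oplus\Omega^{q-2}_{\Fb}$ by the closed forms.

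We identify $k_2(F)$ with the $p$-torsion of $\Br(F)$ by the Merkurjev--Suslin theorem.

\begin{cor}
Every class in $k_2(F)$ of index $p$ and depth less than $m$ is a symbol.
\end{cor}

\begin{proof}
By \ref{ss.DEPTH}, a class of depth $d<m$ has nonzero image in $\gr^d$ over every finite unramified extension of $F$. So its division algebra is not split by such an extension, and in particular is not inertial. By Theorem A it is cyclic. Since $F$ contains the $p$-th roots of unity, it is a symbol algebra.
\end{proof}

Thus the dictionary in \cite[Prop.~19.1]{GP}, which is stated for symbol algebras, applies to every wild division algebra of degree $p$ over $F$.

\begin{cor}
Suppose that $[\Fb:\Fb^{\,p}]=p^n$ and $q\ge2$. Then every class in $k_q(F)$ is a sum of at most $\binom{n+2}q$ symbols.
\end{cor}

\begin{proof}
By Theorem B(b), a class is congruent modulo $U^1k_q(F)$ to a sum of at most $\binom nq+\binom n{q-1}=\binom{n+1}q$ symbols.

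We treat $U^1k_q(F)$ as in \cite{PS}. Lift a $p$-basis of $\Fb$ to units $b_1,\dots,b_n$, and put $b_{n+1}:=\pi$. Apply the surjections of \ref{ss.DEPTH} successively for $d=1,\dots,m$, and collect terms in the first slot. This writes any element of $U^1k_q(F)$ as
\[
\sum_r\{u_r,b_{r_1},\dots,b_{r_{q-1}}\},\qquad u_r\in1+\mfp,
\]
where $r$ runs over the increasing sequences of length $q-1$ in $\{1,\dots,n+1\}$. The total number of symbols is at most $\binom{n+1}q+\binom{n+1}{q-1}=\binom{n+2}q$.
\end{proof}

\end{document}
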